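\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\RR}{\mathsf{R}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{\normalsize\bfseries ON THE HYPERUNIFORMITY OF ACTIVATED RANDOM WALKS\\ IN DIMENSION ONE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-4em}

\begin{center}
\begin{minipage}{13cm}\small
\textbf{Abstract.} We prove that the stationary state of Activated Random Walk on an interval of length $n$ is hyperuniform for every sleep rate: its number of particles differs from $\zeta_c n$ by $O(n^\chi)$, with $\chi<1/2$. This settles the one-dimensional case of a conjecture of Levine and Silvestri. It follows that the ring $\Z_N$ passes from the fast to the slow phase within $o(\sqrt N)$ particles, and that the flow out of a critical interval has an explicit Brownian scaling limit.
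\end{minipage}
\end{center}

\section{Introduction}

Activated Random Walk (ARW) is a conservative particle system used to model self-organized criticality. A particle on $\Z$ is either \emph{active} or \emph{sleeping}. While active, it jumps at rate $1$ to a uniformly chosen neighbor and, if alone, falls asleep at rate $\lambda\in(0,\infty)$. It then stays in place until another particle arrives. There is a critical density $\zeta_c\in(0,1)$, below which the system fixates and above which it stays active \cite{RS,RSZ,HRR}. We refer to \cite{Rolla,LS} for surveys.

In the driven-dissipative version, particles are added to $[1,n]$ one at a time and are killed when they leave it, and the system is stabilized after each addition. Let $\omega_n$ be a sample from the stationary law of this chain, and $\omega_n(I)$ its number of particles in $I$. Levine and Silvestri \cite[Conjecture 26]{LS} conjectured that $\omega_n$ is \emph{hyperuniform}, that is, that its total number of particles $|\omega_n|$ has sublinear variance. Physicists expect this of critical absorbing states in general \cite{HL}. We prove it with a power saving. Throughout, $c$ and $C$ are positive constants that may depend on $\lambda$.

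\begin{theorem}\label{t:hyper}
For every $0<\lambda<\infty$ there is $\chi<1/2$ such that
\[\E\big[(|\omega_n|-\zeta_c n)^2\big]\le Cn^{2\chi}.\]
Moreover, for every $M$ there is $C_M$ such that, for $n\ge2$, with probability at least $1-C_Mn^{-M}$ all intervals $I\subseteq[1,n]$ satisfy $\big|\omega_n(I)-\zeta_c|I|\big|\le C_M|I|^\chi\log n$.
\end{theorem}

Thus the capacity of an interval fluctuates less than the mass of an i.i.d.\ configuration. This gives precise information on the fixed-energy model near $\zeta_c$.

\begin{theorem}\label{t:ring}
Let $\gamma=1/(1-\chi)<2$. Place $(\zeta_c+\varepsilon)N$ active particles arbitrarily on the ring $\Z_N$, where $\varepsilon$ may depend on $N$, and let $\mathcal J$ count all their jumps.
\begin{enumerate}[label=(\roman*),nosep]
\item If $\varepsilon>0$, then $\pr(\mathcal J\ge e^{c\varepsilon^\gamma N})\ge1-Ce^{-c\varepsilon^\gamma N}$.
\item If $\varepsilon\le-N^{-1/\gamma}$, then $\pr(\mathcal J\le N^6)\ge1-C/N$.
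\end{enumerate}
\end{theorem}

For example, start from independent Poisson numbers of particles with mean $\zeta_c+a/\sqrt N$. Then $\mathcal J\ge\exp(N^c)$ with probability tending to $\Phi(a/\sqrt{\zeta_c})$, where $\Phi$ is the normal distribution function, and $\mathcal J\le N^6$ with the complementary limiting probability.

\begin{theorem}\label{t:flow}
Start from i.i.d.\ numbers of active particles on $[1,n]$, with mean $\zeta_c$ and variance $\varsigma^2<\infty$, and stabilize with killing at $0$ and $n+1$. The number $F_n$ of particles killed at $0$ satisfies
\[\frac{F_n}{\varsigma\sqrt n}\ \Longrightarrow\ \sup_{0<t\le1}\frac1t\int_0^tB_s\,ds,\]
where $B$ is a standard Brownian motion.
\end{theorem}

A slow phase on the ring was found in \cite{BGHR} for small $\lambda$. De Lima, Rolla and Terra \cite{LRT} gave a short proof for every $\lambda$ and densities close to $1$. Hoffman, Johnson and Junge \cite{HJJ} showed that the slow phase begins at $\zeta_c$ and that $|\omega_n|=\zeta_cn+o(n)$; see \cite{Forien} for another proof of the latter. Johnson, Junge and Meisel \cite{JJM} extended this law of large numbers to subintervals of logarithmic length. They introduced the fluctuation exponent of $|\omega_n|-\zeta_cn$ and raised the problem of showing that it is below $1$. Theorem~\ref{t:hyper} puts it below $1/2$. Fluctuations on the complete graph are studied in \cite{JKM}, and the critical flow for totally asymmetric jumps in \cite{CR}. Our argument is limited to dimension one, and our $\chi$ is much closer to $1/2$ than to the value near $0.26$ suggested in \cite{JJM}.

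Following \cite{HJJ}, we regard stable odometers as paths in a random environment. Their optimal value is not a sum of local weights, since losing one particle changes the whole continuation of a path. However, for each splitting point it has the law of $\max_h(a(h)+b(h))$, where $a$ and $b$ depend on the two sides, and this maximum is stable under changes near that point. A martingale argument in the spirit of Kesten \cite{Kesten} then gives the exponent $1/2+o(1)$. To go below $1/2$, we show that $a$ alone does not determine the location of the maximum. The idea that delocalization reduces variance comes from \cite{BKS}, and that of repeating the gain over many scales comes from the work of Basu, Sidoravicius and Sly \cite{BSS} on first-passage percolation.

Section~\ref{s:model} fixes the construction of the model and Section~\ref{s:paths} introduces paths. In Section~\ref{s:thms} we deduce the theorems from one estimate on paths. Section~\ref{s:scheme} reduces that estimate to an inequality between scales, which is proved in Section~\ref{s:mart}. The delocalization estimate is in Section~\ref{s:deloc}, and the estimates involving a single scale are in Section~\ref{s:one}.

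\section{Description of the model}\label{s:model}

We use the site-wise construction \cite[Section 2]{Rolla}. Initial configurations $\eta$ contain only active particles. Each site $x$ has an i.i.d.\ stack of instructions. Let $\LL_x(j)$ and $\RR_x(j)$ count the left and right jumps among its first $j$ jump instructions. Let $\sigma_x(j)$ be the indicator that a sleep instruction lies between jumps $j$ and $j+1$. These marks are i.i.d.\ Bernoulli variables of mean $\lambda/(1+\lambda)$, independent of the jumps.

Stabilize $\eta$ on a ring, or on an interval with killing outside, and let $u(x)$ be the number of jumps from $x$. We call $u$ the \emph{odometer}. It satisfies
\begin{equation}\label{e:stable}
\eta(x)+\RR_{x-1}(u(x-1))+\LL_{x+1}(u(x+1))-u(x)\le\sigma_x(u(x)),
\end{equation}
the left side being the final number of particles at $x$. The \emph{least action principle} says that the odometer is the smallest nonnegative solution of \eqref{e:stable}. Indeed, consider the first legal jump that would exceed a given solution, say at $x$. By \eqref{e:stable}, the jumping particle is alone at $x$ and has read a sleep instruction since the last jump from $x$. So it is asleep, a contradiction.

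As in \cite{HJJ}, we extend the stacks to all $j\in\Z$, keeping $\LL_x(0)=\RR_x(0)=0$. We declare jump number $0$ to be a left jump and sample everything else independently. \emph{Column} $h$ of site $x$ is the interval $\{j:\LL_x(j)=h\}$, with its marks. On this column, $\RR_x$ takes consecutive values $r_x(h),\dots,r_x(h+1)$. The columns are i.i.d., $r_x(0)=0$, and the increments of $r_x$ are geometric with mean $1$.

We use two further facts about ARW. Stabilizing a configuration with at least one active particle at every site of $[1,n]$ produces the law of $\omega_n$ \cite{LL}. Also, $\E|\omega_n|/n\to\zeta_c$ \cite{HJJ}.

\section{Paths and their properties}\label{s:paths}

We refer to the edge $(z,z+1)$ as \emph{time} $z$. A \emph{cell} is a pair $(h,v)\in\Z^2$, with \emph{height} $h$ and \emph{slope} $v$. A \emph{path} on $[x,y]$ is a sequence of cells $(h_z,v_z)_{x\le z\le y}$ such that for each site $z\in(x,y]$ there is $j\in\Z$ with
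\[\LL_z(j)=h_{z-1},\qquad \RR_z(j)=h_z-v_z,\qquad \eta(z)+v_z-v_{z-1}\le\sigma_z(j).\]
Paths correspond to integer solutions of \eqref{e:stable}, through $h_z=\LL_{z+1}(u(z+1))$ and $v_z=h_z-\RR_z(u(z))$. The slope is thus the net flow to the left. This is a variant of the layer percolation of \cite{HJJ}, where the invariance and the branching structure below also appear.

A path \emph{rises by} $g$ if $v_z-v_y\ge g$ for some $y\le z$. A path starting (or ending) at a specified cell is \emph{$g$-flat} if all its slopes are within $g$ of the slope of that cell. A \emph{flow line} with integer slopes $(q_z)$ is a sequence satisfying $f_z=r_z(f_{z-1})+q_z$.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The slope of a path increases by at most $1$ per step. Increasing its initial slope, or replacing its last cell $(h,v)$ by $(h-1,v-1)$, gives another path.

\item\label{P2} \emph{Splicing.} Suppose two paths have $h_x<h'_x$, and $z>x$ is the first time with $h_z\ge h'_z$. There is a path that agrees with the first before $z$ and with the second after $z$. Its cell at time $z$ has height $h_z'$ and slope in $[v'_z,v_z]$.

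\item\label{P3} \emph{Invariance.} Take a flow line with deterministic start and slopes, and renumber the columns at each site $z$ so that column $f_{z-1}$ becomes column $0$. The renumbered columns are again i.i.d. In particular, those below the line are independent of the others. The map $(h_z,v_z)\mapsto(h_z-f_z,v_z-q_z)$ takes the paths for $\eta$ onto the paths, in the renumbered stacks, for $\eta(z)+q_z-q_{z-1}$.

\item\label{P4} \emph{Comparison.} A path with $h_x\ge f_x$ and $v_z\ge q_z$ for $z>x$ stays weakly above the flow line. A path with $h_x<f_x$ and $v_z<q_z$ stays strictly below it. If $|f_0|+\sum_{z\le k}|q_z|\le H$ and $0<\rho\le H$, then
\begin{equation}\label{e:noise}
\pr\Big(\max_{y\le k}\Big|f_y-f_0-\sum_{z=1}^yq_z\Big|\ge\rho\Big)\le2e^{-c\rho^2/(kH)}.
\end{equation}

\item\label{P5} \emph{Reflection.} Reversing the sites and exchanging left with right turns a path into the path $(h_z-v_z,-v_z)$, read backwards. This operation preserves the law of the original one-sided stacks, and a path with positive heights uses only those.
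\end{enumerate}

Properties \ref{P1} and \ref{P5} are immediate. For \ref{P2}, use the slope $h'_z-(h_z-v_z)$, noting that $h_z-v_z\le h'_z-v'_z$ because $\RR_z$ is monotone. Property \ref{P3} holds because $f_{z-1}$ is independent of the stack at $z$. The comparisons in \ref{P4} follow from $r_z(h_{z-1})\le h_z-v_z\le r_z(h_{z-1}+1)$. Finally, the deviation in \eqref{e:noise} is a martingale. Until it reaches $\rho$, each increment is, up to sign, a sum of at most $2H$ centered geometric variables, so Chernoff's bound applies.

For $\eta=0$, let $S_n$ be the largest slope at time $n$ of a path from the cell $(0,0)$ at time $0$. By \ref{P3}, $\E S_n$ is superadditive. Let $\zeta_*=\lim\E S_n/n=\sup\E S_n/n$. We call $\eta$ \emph{balanced} if $\big|\eta(I)-\zeta_*|I|\big|<1$ for all intervals $I$. An example is $\eta(z)=\lfloor\zeta_*z\rfloor-\lfloor\zeta_*(z-1)\rfloor$. For balanced $\eta$, write $X_n$ for the largest slope at time $n$ of a path from $(0,0)$. It has the law of $S_n-\eta((0,n])$, so
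\begin{equation}\label{e:mean}
\E X_n\le1\qquad\text{and}\qquad\E X_n=o(n).
\end{equation}
From now on we omit integer parts where they play no role.

\section{From paths to particles}\label{s:thms}

The three theorems follow from the next proposition, whose proof occupies the remaining sections.

\begin{proposition}\label{p:main}
There is $0<\chi_0<1/2$ such that, for balanced $\eta$, $n\ge1$ and $g>0$, the following holds with probability at least $1-Ce^{-cg/n^{\chi_0}}$. All paths on $[0,n]$ from $(0,0)$ have slopes at most $g$, and one of them is $g$-flat.
\end{proposition}

By \ref{P3}, the proposition applies to any starting cell and any $\eta$, after a deterministic change of slopes. We fix $\chi\in(\chi_0,1/2)$.

\begin{proof}[Proof of Theorem~\ref{t:hyper}]
We obtain $\omega_n$ by stabilizing $\eta=2$. Each particle follows a killed simple random walk. So, outside an event of probability $Ce^{-cn}$, there are at most $2n^4$ jumps, and the path of the odometer uses cells from a deterministic set of size $Cn^8$. As in \cite{JJM}, we take a union bound over this set.

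Fix one of these cells, a time $x$ and $\ell\le n$, and let $g=C_M\ell^{\chi_0}\log n$. Use \ref{P3} to move the cell to $(0,0)$ and to replace $\eta$ by a fixed balanced sequence. In these coordinates, the slope of the odometer changes across an interval $I$ by $\omega_n(I)-\zeta_*|I|+O(1)$. We require the conclusion of Proposition~\ref{p:main}, with length $2\ell$, from $(0,0)$ and from $(-1,-1)$. We also require two flow lines to stay within $g\ell$ of their means. The first starts at $-1$ and has slope $-g-1$. The second starts at $1$, has slope $g+1$ for $\ell$ steps, and then slope $-8g$ for $\ell$ steps. With probability at least $1-C_Mn^{-M}$, all this holds for all choices of the cell, $x$ and $\ell$. The upper bound on $\omega_n(I)-\zeta_*|I|$ follows at once.

Suppose that $x+2\ell\le n$ and that the slope of the odometer drops by $10g$ between $x$ and $x+\ell$. Its path then stays below the second flow line, and has height at most $-5g\ell$ at time $x+2\ell$. At that time the flat path from $(-1,-1)$ has height at least $-4g\ell$. By \ref{P1} and \ref{P2}, we can leave the path of the odometer at time $x$, follow the flat path, and rejoin it. This gives a solution of \eqref{e:stable} which is smaller than the odometer at $x+1$.

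This solution is nonnegative. Otherwise, in the original coordinates, a maximal interval where it is negative would be entered with slope at most $0$ and left with slope at least $0$, whereas slopes strictly decrease when $\eta=2$. We have contradicted the least action principle.

So the lower bound holds for intervals $(x,y]$ with $y-x\le n-y$. Any interval is a union of such intervals with geometrically decreasing lengths, plus at most one site. This proves the second assertion with $\zeta_*$ and $\chi_0$ in place of $\zeta_c$ and $\chi$. In particular $\E|\omega_n|/n\to\zeta_*$, so $\zeta_*=\zeta_c$. Taking $M=2$ gives the first assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ring}]
(i) We may assume $\varepsilon\le1$. Call a path \emph{proper} if the numbers $\eta(z)+v_z-v_{z-1}$ are nonnegative, and call their sum its \emph{load}. When $\eta=0$, proper paths of length $\ell'\le\ell$ from $(0,0)$ have slopes in $[0,\ell]$. By \ref{P4}, the number of their endpoints has second moment at most $C\ell^6$. Let $\theta=c\ell^{-\chi_0}$. By \ref{P3}, Proposition~\ref{p:main} and Cauchy--Schwarz, for any $\eta$ and any starting cell,
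\[\E\sum_{\text{endpoints}}e^{\theta(\text{load}-\zeta_c\ell')}\le C\ell^3.\]
Cut the ring at an edge. If $\mathcal J\le J$, the odometer gives a proper path of load $(\zeta_c+\varepsilon)N$ from one of $(J+1)^2$ cells. Hence, for $\ell\le N$,
\[\pr(\mathcal J\le J)\le(J+1)^2(C\ell^3)^{2N/\ell}e^{-\theta\varepsilon N}.\]
Take $\ell=\lceil A\varepsilon^{-\gamma}\rceil$, so that $\theta\varepsilon\ell\ge cA^{1-\chi}\ell^{\chi-\chi_0}$. For a large constant $A$, the bound is at most $(J+1)^2e^{-N/\ell}$, which proves (i). If $\ell>N$, then $\varepsilon^\gamma N\le A$ and there is nothing to prove.

(ii) Set $u(0)=N^3$. Add $\RR_0(N^3)$ particles at $1$ and $\LL_0(N^3)$ at $N-1$, and let $u$ on $[1,N-1]$ be the odometer with killing at $0$. First move only particles that share a site. While some site is empty, each added particle fills one with probability at least $1/N$. So the interval fills with active particles, except with probability $Ce^{-cN}$, and its final state is then stationary. By the previous proof, with probability at least $1-C/N$ it retains at least $\zeta_cN-N^\chi$ particles. In that case the left side of \eqref{e:stable} at $0$ is nonpositive, and $\mathcal J\le\sum_xu(x)$ by least action. This sum has mean at most $CN^5$, and Markov's inequality concludes.
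\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:flow}]
Let $U_z=\eta((0,z])-\zeta_cz$ and $m_n=\max_{x\le n}\frac1x\sum_{z\le x}U_z$. By Donsker's theorem it suffices to show that $F_n-m_n=o(\sqrt n)$ in probability.

Fix $\varepsilon>0$. For small $\delta$, with probability close to $1$ we have $|U_z|\le\varepsilon\sqrt n/2$ for $z\le\delta n$ and $|U_z|\le\sqrt n/\delta$ for $z\le n$. Condition on such an $\eta$. With probability tending to $1$, the following holds for all $0\le v\le\lceil m_n+\varepsilon\sqrt n\rceil$. Every path from $(v,v)$ has $v_z<v-U_z+n^\chi$, some path has $v_z\ge v-U_z-n^\chi$, and the corresponding flow lines stay within $n^{1.3}$ of their means.

For $v=\lceil m_n+\varepsilon\sqrt n\rceil$, the lower flow line has positive slopes up to time $\delta n$, and mean at least $\varepsilon\delta n^{3/2}/2$ afterwards. So a path from $(v,v)$ has nonnegative heights, and $F_n\le v$ by least action. Conversely, the path of the odometer starts at $(F_n,F_n)$. If $F_n\le m_n-\varepsilon\sqrt n$, the maximum defining $m_n$ is attained at some $x>\delta n$. The upper flow line then gives $h_x\le-\varepsilon\delta n^{3/2}+o(n^{3/2})<0$, which is impossible.
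\end{proof}

\section{Comparing scales}\label{s:scheme}

In the rest of the paper $\eta$ is balanced, and all estimates are uniform in $\eta$. The word \emph{dyadic} refers to the numbers $1,2,4,\dots$

Consider the event that some path with times in $[0,k]$ starts at a height in $[-kg,kg]$ with slope $0$, ends with slope $g$, and has all slopes in $[0,g]$. The path may start at any time. Let $p(k,g)$ be the largest probability of this event over balanced $\eta$. A small $p_0>0$ and a large dyadic $g_0$ will be fixed in Section~\ref{s:one}. For dyadic $k$, let $s(k)$ be the least dyadic $g\ge g_0$ with $p(k,g)\le p_0$, and put
\[w_k=\max_{\ell\le k\text{ dyadic}}(k/\ell)^{1/10}s(\ell).\]
Then $k^{1/10}\le w_k\le Ck$. The next two lemmas, proved in Section~\ref{s:one}, say that $w_k$ controls the fluctuations in both directions.

\begin{lemma}\label{l:rise}
Let $\ell$ be dyadic and $1\le g\le\Delta$. The probability that some path with times in $[0,\ell]$, heights in $[-\ell\Delta,\ell\Delta]$ and slopes in $[-\Delta,\Delta]$ rises by $g$ is at most $C(\Delta/g)^2e^{-cg/w_\ell}$. For paths starting at time $0$, it suffices to restrict the initial height.
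\end{lemma}

\begin{lemma}\label{l:flat}
For dyadic $\ell$ and $g>0$, with probability at least $1-Ce^{-cg/w_\ell}$, every cell of $[0,\ell w_\ell]\times[0,w_\ell]$ starts a $g$-flat path on $[0,\ell]$.
\end{lemma}

Suppose a path from $(0,0)$ first reaches slope $g$ by time $\ell$. Let $\Delta$ be the least of $g,2g,4g,\dots$ that bounds $|v|$ until then. The path rises by $\Delta/2$, so summing Lemma~\ref{l:rise} over $\Delta$ gives
\begin{equation}\label{e:upper}
\pr(\text{some path from $(0,0)$ reaches slope $g$ by time $\ell$})\le Ce^{-cg/w_\ell}.
\end{equation}
Also, a path counted by $p(2k,g)$ rises by $g/2$ in one half of $[0,2k]$. By \ref{P4}, all such paths keep $|h|\le10kg$, except with probability $Ce^{-cg}$. So Lemma~\ref{l:rise} gives $s(2k)\le Cw_k$, and
\begin{equation}\label{e:doubling}
2^{1/10}w_k\le w_{2k}\le Cw_k.
\end{equation}

\begin{proposition}\label{p:scales}
If the dyadic number $K$ is large, and the dyadic number $k$ is large depending on $K$, then
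\[\text{(i)}\quad s(Kk)\le K^{0.51}w_k,\qquad\qquad\text{(ii)}\quad s(Kk)\le\tfrac12\sqrt K\,w_k.\]
\end{proposition}

Item (i) is a step towards (ii). Each item implies the same bound for $w_{Kk}$, for $K$ larger still. Indeed, $w_{Kk}$ is the maximum of $K^{1/10}w_k$ and of the numbers $(K/K')^{1/10}s(K'k)$ with $K'\le K$. We bound these by the proposition when $K'$ is large and by \eqref{e:doubling} otherwise. Iterating with a fixed $K$, item (i) therefore yields
\begin{equation}\label{e:growth}
w_{Lk}\le CL^{0.51}w_k\qquad\text{for all dyadic $L$ and $k$.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:main}]
Iterating $w_{Kk}\le\frac12\sqrt Kw_k$ for a fixed large $K$ gives $w_n\le Cn^{\chi_0}$, with $\chi_0=\frac12-\frac{\log2}{\log K}$. Now apply \eqref{e:upper} and Lemma~\ref{l:flat}, after rounding $n$ up to a dyadic number.
\end{proof}

\section{Upper bound for the fluctuations}\label{s:mart}

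This section proves Proposition~\ref{p:scales}. Here and in Section~\ref{s:deloc}, $K$ is large and $k$ is large depending on $K$. We write $o(1)$ for a quantity that vanishes as $k\to\infty$ with $K$ fixed. An event is \emph{very likely} if, for every $M$, its probability is at least $1-K^{-M}$ once $K$ and then $k$ are large enough. Put
\[n=Kk,\quad w=w_k,\quad\Lambda=\log^2K,\quad V=\Lambda w_n,\quad H=10\Lambda nV,\quad k_-=K^{-30}k,\quad\rho=kw^{3/4}.\]
By \eqref{e:doubling}, $K^{-C}w\le w_\ell\le K^Cw$ for $\ell\in[k_-,n]$. In particular, $\rho=o(1)\,\ell w_\ell$ for these $\ell$.

\subsection{Good environments}

The \emph{window} consists of the cells with $|h|\le2H$ and $|v|\le\Lambda V$, at times in $[0,n]$. The \emph{grid times} are the multiples of $k_-$ in $[0,n]$. We call the environment \emph{good} if the following hold.

\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} Every path or flow line on $[x,y]\subseteq[0,n]$ that meets the window and has slopes in $[q,q']\subseteq[-\Lambda V,\Lambda V]$ satisfies $q(y-x)-\rho\le h_y-h_x\le q'(y-x)+\rho$.
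\item\label{G2} For dyadic $\ell\in[k_-,n]$, no path in the window rises by $\Lambda w_\ell$ within $\ell$ steps.
\item\label{G3} For these $\ell$, every cell of the window at a grid time starts a $\Lambda w_\ell$-flat path of length $\ell$. If its height is at least $H/2$, it also ends one.
\item\label{G4} Let $\Delta\in\{V,2V,4V,\dots\}$, and consider paths with times in $[0,n]$ and slopes in $[-\Delta,\Delta]$. None that starts at a grid time within $10n\Delta$ of height $H$ rises by $\Delta/20$. Those from $(H,0)$ at time $0$ stay within $2n\Delta$ of height $H$.
\end{enumerate}

The environment is very likely good. For \ref{G1}, compare with flow lines of constant slope started at heights in $[-3H,3H]$. Their number is polynomial in $k$. By \eqref{e:noise}, each deviates by $\rho/2$ with probability at most $2\exp(-K^{-C}\sqrt w)$, and $w\ge k^{1/10}$. So \ref{G1} fails with probability $o(1)$. The last assertion of \ref{G4} also follows from \eqref{e:noise}. The other assertions follow from Lemmas~\ref{l:rise} and~\ref{l:flat}, with \ref{P3} and a union bound over $K^C$ translates.

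For paths \emph{ending} at a given cell we have used \ref{P5}. This is legitimate because, by \eqref{e:noise}, the reflected paths keep positive heights outside an event of probability $o(1)$. We will use reflection in the same way again, which is the reason for working near height $H$.

All cells used below in good environments, once Lemma~\ref{l:local}(i) is proved, have slope $O(V)$ and height within $O(nV)$ of $0$ or $H$. They therefore lie in the window.

\begin{lemma}\label{l:net}
If $\Lambda^2w\le g\le V$, then $p(n,g)\le K^C\max_{j\le K,\,\eta}\pr(X_{jk}\ge g/2)+1/K$.
\end{lemma}

\begin{proof}
In a good environment, take a path counted by $p(n,g)$ and trim it to an interval $[x,y]$ with endpoints in $k\Z$. By \ref{G2}, $v_y-v_x\ge g-2\Lambda w$. Choose $(h,v)\in kw\Z\times w\Z$ with $0<h_x-h\le kw$ and $3\Lambda w\le v-v_x\le4\Lambda w$. By \ref{G1}--\ref{G3}, a flat path from $(h,v)$ overtakes the given path by time $x+k$. Splicing gives a path from $(h,v)$ with slope at least $v+g/2$ at time $y$. There are at most $K^C$ choices of $(x,y,h,v)$.
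\end{proof}

\subsection{Splitting at a given time}

Fix a multiple $n'\le n$ of $k$. Let $X$ be the largest slope at time $n'$ of a path from $(H,0)$ at time $0$, so that $X$ has the law of $X_{n'}$. Let $\F_x$ be generated by the stacks at sites up to $x$.

A cell at a given time is \emph{viable} if some path from it has nonnegative slope at time $n'$. Increasing the slope preserves viability. For a multiple $x\le n'$ of $k$, define
\begin{align*}
a(h)&=\max\{v:\text{a path from $(H,0)$ reaches $(h,v)$ at time $x$}\},\\
b(h)&=-\min\{v:(h,v)\text{ is viable at time }x\},\qquad T=\max_h\big(a(h)+b(h)\big),
\end{align*}
with $\max\emptyset=-\infty$. Let $h^*$ be a maximizer, chosen by a fixed rule. Note that $a$ is $\F_x$-measurable and $b$ is independent of $\F_x$.

Let $\mathcal A$ be the set of cells reached at time $x$. By \ref{P3} with constant slope $t$, the conditional probability that a path from $\mathcal A$ ends with slope at least $t$ equals the conditional probability that $\mathcal A-(0,t)$ contains a viable cell. Therefore
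\begin{equation}\label{e:samelaw}
\text{$X$ and $T$ have the same conditional law given $\F_x$.}
\end{equation}

\begin{lemma}\label{l:local}
In a good environment the following hold.
\begin{enumerate}[label=(\roman*),nosep]
\item Paths from $(H,0)$ to $(h^*,a(h^*))$ have $|v|\le8V$, and $|h^*-H|\le16nV$.
\item If $|h-H|\le20nV$, paths from $(h,-b(h))$ to a nonnegative slope at time $n'$ have $|v|\le4V$.
\item Let $\ell\in[k_-,n]$ be dyadic and $0\le t\le C\ell V$. If $\ell\le n'-x$ and $|h-H|\le20nV$, then $b(h-t)\ge b(h)-t/\ell-4\Lambda w_\ell$. If $\ell\le x$ and a path from $(H,0)$ with slopes $O(V)$ reaches $(h,v)$ at time $x$, then $a(h-t)\ge v-t/\ell-4\Lambda w_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ range over $V,2V,4V,\dots$ By \ref{G3}, $b\ge-2V$ in the window and $T\ge-3V$. Next, $b(h)\le\Delta/20$ whenever $|h-H|\le10n\Delta$. Otherwise, stop a path witnessing viability when its slope first reaches $0$. It violates \ref{G4} for the least $\Delta'\ge\Delta$ that bounds its slopes.

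Observe that a path with $\max|v|>\Delta/2$ rises by $\Delta/4$, unless it starts with slope above $\Delta/4$ or ends with slope below $-\Delta/4$. With \ref{G4}, this gives (ii). For (i), take the least $\Delta$ bounding the slopes of the path. If $\Delta>V$, then $a(h^*)<-\Delta/4$, while $b(h^*)\le\Delta/20$. Hence $-3V\le T<-\Delta/5$, and $\Delta\le8V$.

For (iii), let $t\ge1$. By \ref{G2}, a path as in (ii) has slopes at most $-b(h)+\Lambda w_\ell$ during its first $\ell$ steps. By \ref{G1}, the flat path from $(h-t,-b(h)+t/\ell+3\Lambda w_\ell)$ overtakes it, and we splice. Similarly, the path to $(h,v)$ has slopes at least $v-\Lambda w_\ell$ during its last $\ell$ steps. At time $x-\ell$ it is therefore below the flat path ending at $(h-t,v-t/\ell-3\Lambda w_\ell)$, and we splice again.
\end{proof}

Now take two good environments that differ only at sites in $(x-k,x]$, and let $T'$ be the value of $T$ in the second. Suppose that in the second a path with slopes $O(V)$ reaches $(h^*+d,a(h^*)-g)$. Lowering either this cell or the viable cell at $h^*$ by $|d|$, Lemma~\ref{l:local}(iii) gives
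\begin{equation}\label{e:repair}
T'\ge T-g-|d|/\ell-4\Lambda w_\ell\qquad\text{for }\ell\in\{k_-,k\},\ |d|\le C\ell V.
\end{equation}
(If $x=n'$, then $b=0$ and no lowering is needed.)

Let the optimal path in the first environment be at $(h_1,v_1)$ at time $x-k$, and put $m=(h^*-h_1)/k$. By \ref{G1} and \ref{G2}, $v_1\ge m-2\Lambda w$ and $a(h^*)\le m+2\Lambda w$. In the second environment, \ref{P1} lets us continue along a flat path from $(h_1,m-2\Lambda w)$. So \eqref{e:repair} applies with $g\le C\Lambda w$ and $|d|\le Ck\Lambda w$. By symmetry,
\begin{equation}\label{e:lip}
|T-T'|\le C\Lambda w.
\end{equation}

\subsection{The martingale}

Let $\M_i=\E[X\mid\F_{ik}]$ and $\nu_i=\operatorname{Var}(\M_i\mid\F_{(i-1)k})$. By \eqref{e:mean}, $\M_0\le1$. We use Freedman's inequality \cite{Freedman} in the form
\begin{equation}\label{e:freedman}
\pr\Big(X-\M_0\ge t,\ \max_i(\M_i-\M_{i-1})\le B,\ \sum_i\nu_i\le\nu\Big)\le e^{-t^2/(2\nu+2Bt)}.
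\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:scales}(i)]
Split at $x=ik$, and obtain $T'$ by resampling the sites in $(x-k,x]$. By \eqref{e:samelaw}, $\M_i-\M_{i-1}=\E[T-T'\mid\F_x]$. By \eqref{e:upper} and Lemma~\ref{l:flat}, $\E T^4\le Cw_n^4\le K^Cw^4$. So the contribution of environments that are not good has $L^2$ norm at most $K^{-M}w$, for any $M$. By \eqref{e:lip}, it is very likely that
\begin{equation}\label{e:incr}
|\M_i-\M_{i-1}|\le C\Lambda w\quad\text{and}\quad\nu_i\le C\Lambda^2w^2\qquad\text{for all }i.
\end{equation}
By \eqref{e:freedman}, it is very likely that $X\le\Lambda^2\sqrt Kw$. If $s(n)>K^{0.51}w$, Lemma~\ref{l:net} then gives $p(n,s(n)/2)\le p_0$, against the definition of $s(n)$.
\end{proof}

We may now use \eqref{e:growth}. Put $D=\Lambda kV$, so that $D\le K^{0.52}kw$. The improvement in (ii) comes from the following statement, proved in Section~\ref{s:deloc}.

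\begin{proposition}\label{p:deloc}
Fix $M$. Suppose that $w_n>\frac12\sqrt Kw$ and $K^{0.9}k\le x\le n'-K^{0.9}k$. With probability at least $1-K^{-M}$, every interval $I$ of length $7D$ satisfies
\[\pr(\text{the environment is good and }h^*\in I\mid\F_x)\le\Lambda^{-10}.\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:scales}(ii)]
Suppose $s(n)>\frac12\sqrt Kw$, and let $x=ik$ be as in Proposition~\ref{p:deloc}. Start flow lines of slope $0$ at time $x-k$ from the heights $jD$, for $0\le j\le J=\lceil2H/D\rceil\le CK$. For $j<J$, \emph{strip} $j$ consists of the columns at sites in $(x-k,x]$ from line $j$, included, to line $j+1$, excluded. The remaining columns, renumbered from the two extreme lines, form strip $J$. By \ref{P3}, the strips are independent. Stacking them recovers the environment in $(x-k,x]$.

Resample strip $j$, and suppose both environments are good. If $|h^*-jD|>3D$, the optimal path avoids this strip, by \ref{G1} and Lemma~\ref{l:local}(i). It then survives with the same slopes. Its final height changes by at most the change in the width of the strip, hence by at most $4\rho$. So \eqref{e:repair} with $\ell=k_-$ gives $T'\ge T-w/K$, because $w_{k_-}\le K^{-3}w$. If $|h^*-jD|\le3D$, we use \eqref{e:lip}.

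Let $\pi_j=\pr(\text{good},\,|h^*-jD|\le3D\mid\F_x)$, so that $\sum_j\pi_j\le7$. We have shown that resampling strip $j$ decreases $\M_i=\E[T\mid\F_x]$ by at most $C\Lambda w\pi_j+w/K$, plus a term of $L^2$ norm at most $K^{-M}w$. The Efron--Stein inequality bounds a variance by the sum of the expected squared decreases. With Proposition~\ref{p:deloc} and Markov's inequality, it gives
\[\nu_i\le C\Lambda^2w^2\,\E\big[\max_j\pi_j\mid\F_{x-k}\big]+Cw^2/K\le C\Lambda^{-8}w^2\]
outside an event of probability $K^{3-M}$.

For the other $O(K^{0.9})$ indices we use \eqref{e:incr}. Thus $\sum_i\nu_i\le C\Lambda^{-8}Kw^2$ outside an event of probability $2K^{4-M}$, and \eqref{e:freedman} gives $\pr(X\ge\sqrt Kw/8)\le K^{5-M}$. For a large fixed $M$, Lemma~\ref{l:net} yields $p(n,s(n)/2)\le p_0$, a contradiction.
\end{proof}

\section{Delocalization estimate}\label{s:deloc}

We prove Proposition~\ref{p:deloc}. Moving down from any height, $a$ does not decrease much at most scales. Moving down from a fixed height, $b$ is likely to increase by more than that at one of these scales. So a height chosen in view of $a$ is unlikely to be the maximizer.

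Call a dyadic $\kappa$ \emph{sharp} if $s(\kappa)=w_\kappa$.

\begin{lemma}\label{l:past}
Given $M$ and $\varepsilon>0$, there is $\psi$ such that the following has probability at least $1-K^{-M}$. For every cell $(h,v)$ reached at time $x$ by a path from $(H,0)$ with slopes in $[-8V,8V]$, all but $\varepsilon\log K$ of the dyadic $Y\in[K^{0.6}k,K^{0.85}k]$ satisfy
\begin{equation}\label{e:past}
a(h-t)\ge v-\psi w_Y-t/(2Y)\qquad\text{for }0\le t\le13VY.
\end{equation}
\end{lemma}

\begin{lemma}\label{l:future}
Given $\psi$ and $\varepsilon>0$, there are $c'>0$ and a power $L$ of $32$ with the following property. Fix $h_0$ with $|h_0-H|\le20nV$. Fix a set $\mathcal Y$ of at least $\varepsilon\log K$ numbers $L^{1.8}\kappa$, with $\kappa\in[K^{0.6}k,K^{0.8}k]$ sharp. The probability that the environment is good and that all $Y\in\mathcal Y$ satisfy
\begin{equation}\label{e:future}
b(h_0-t)\le b(h_0)+\psi w_Y+t/(2Y)\qquad\text{for }0\le t\le12VY
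\end{equation}
is at most $\exp(-c'\log K/\log\log K)$, even conditionally on $\F_x$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:deloc}]
By \eqref{e:growth} and the hypothesis on $w_n$, as $\kappa$ goes from $K^{0.6}k$ to $K^{0.8}k$, the value $w_\kappa$ goes from at most $CK^{0.306}w$ to at least $cK^{0.398}w$. If $\kappa$ is not sharp, then $w_\kappa=2^{1/10}w_{\kappa/2}$, and these steps contribute a factor at most $K^{0.02}$ in total. By \eqref{e:doubling}, the range contains at least $2\varepsilon\log K$ sharp scales, for some constant $\varepsilon>0$. Take $\psi$ from Lemma~\ref{l:past}, and then $L$ from Lemma~\ref{l:future} applied to $\psi+1$.

Condition on $\F_x$ in the event of Lemma~\ref{l:past}. Among the cells considered there with height in $I$, let $(h,v)$ have the largest slope. If there is none, Lemma~\ref{l:local}(i) concludes. Let $h_0=\min I$. Let $\mathcal Y$ consist of the numbers $L^{1.8}\kappa$, with $\kappa$ sharp in the above range, that satisfy \eqref{e:past} for this cell. There are at least $\varepsilon\log K$ of them.

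Suppose the environment is good and $h^*\in I$. Then $a(h^*)\le v$. Lemma~\ref{l:local}(iii), with $\ell$ of order $K^{0.55}k$, gives $b(h^*)\le b(h_0)+w_Y/2$ for all $Y\in\mathcal Y$. Hence
\[b(h_0-t)\le T-a(h_0-t)\le b(h^*)+\psi w_Y+\frac{t+7D}{2Y}\le b(h_0)+(\psi+1)w_Y+\frac t{2Y}\]
for $0\le t\le12VY$. By Lemma~\ref{l:future}, this has conditional probability at most $\Lambda^{-10}$.
\end{proof}

In the two remaining proofs of this section, time is measured from $x$.

\subsection{The profile of the past}

\begin{proof}[Proof of Lemma~\ref{l:past}]
Let $\delta=1/40$. Fix a cell $(h^\circ,v^\circ)\in kw\Z\times w\Z$ in the window. For dyadic $\ell\in[k,2K^{0.85}k]$, let $Q(\ell,\Delta)$ be the set of cells of the window, at times $z\in[-2\ell,-\ell]$, with
\[h\ge H/2,\qquad|v-v^\circ|\le\Delta,\qquad|h-h^\circ-v^\circ z|\le\ell\Delta.\]
Let $\xi_\ell$ be the least integer $\xi\ge1$ such that, for every dyadic $A$, the following holds with $g=\xi A^\delta w_\ell$. No path in $Q(\ell,Aw_\ell)$ rises by $g$, and every cell of this set at time $-\ell$ ends a $g$-flat path of length $\ell$. We truncate $\xi_\ell$ at $\lceil\Lambda\rceil$, which changes nothing in a good environment.

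Outside an event of probability $o(1)$, the flow line of slope $v^\circ$ started on the line $h^\circ+v^\circ z$ stays within $\rho$ of it. So \ref{P3}, Lemma~\ref{l:rise} and the reflection of Lemma~\ref{l:flat} give
\[\pr(\xi_\ell>t)\le\sum_ACA^2e^{-ctA^\delta}+o(1)\le Ce^{-ct}\qquad\text{for }1\le t\le\lceil\Lambda\rceil.\]
The $\xi_\ell$ depend on disjoint sets of sites. By Chernoff's bound, with probability at least $1-K^{-M-1}$ we have $\sum_\ell\xi_\ell\le C_M\log K$ for all $K^C$ choices of $(h^\circ,v^\circ)$. Assume this, and that the environment is good.

Given $(h,v)$, take the nearest $(h^\circ,v^\circ)$ and put $\Xi_Y=\sum_{\ell\le2Y}(\ell/Y)^{1/20}\xi_\ell$. Then $\sum_Y\Xi_Y\le CC_M\log K$. So $\Xi_Y\le CC_M/\varepsilon$ for all but $\varepsilon\log K$ values of $Y$. Fix one of these values.

Let $\Delta\ge\psi w_Y/4$. Say that a cell at a time $z\in[-4Y,0]$ is \emph{close} if its slope is within $2\Delta$ of $v^\circ$ and its height is within $20\Delta Y$ of $h^\circ+v^\circ z$. During $[-2\ell,-\ell]$, the close cells that we use belong to $Q(\ell,20\Delta Y/\ell)$. During $[-k,0]$ we use \ref{G2} and \ref{G3}. The corresponding values of $g$ add up to at most
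\begin{equation}\label{e:sum}
\Lambda w+C\sum_{\ell\le2Y}\xi_\ell\Big(\frac{\Delta Y}{\ell w_\ell}\Big)^\delta w_\ell\le C(1+\Xi_Y)\Delta^\delta w_Y^{1-\delta}<\Delta/4,
\end{equation}
if $\psi$ is large. Here we used \eqref{e:doubling} and $(1-\delta)/10-\delta\ge1/20$.

We claim that the path to $(h,v)$ has slopes above $v-\psi w_Y/4$ on $[-4Y,0]$. If not, restrict it to $[z,0]$, where $z$ is the last time at which this fails. Let $\Delta$ be the largest distance from $v$ of its slopes on $[z,0]$. It rises by $\Delta$, and all its cells are close by \ref{G1}. This contradicts \eqref{e:sum}.

Now let $\Delta=\psi w_Y+t/(2Y)$. Build a path backwards from $(h-t,v-\Delta)$ by joining flat paths on $[-k,0],[-2k,-k],\dots,[-4Y,-2Y]$. By induction and \eqref{e:sum}, its slopes stay within $\Delta/4$ of $v-\Delta$ and its cells stay close. At time $-4Y$, it is above the path to $(h,v)$ by at least $3\Delta Y-t-\psi w_YY-2\rho>0$. Splicing gives $a(h-t)\ge v-\Delta$.
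\end{proof}

\subsection{The profile of the future}

\begin{proof}[Proof of Lemma~\ref{l:future}]
\emph{Steep paths.} Let $\kappa$ be large and sharp. Then $p(\kappa,w_\kappa/2)>p_0$. Apply Lemma~\ref{l:net} with $n=\kappa$, $g=w_\kappa/2$, and a large constant in place of $K$; its hypothesis holds by \eqref{e:doubling}. We find $\kappa'\le\kappa$ such that $\pr(X_{\kappa'}\ge w_\kappa/5)\ge c$, for every balanced $\eta$ by \ref{P3}. A path realizing this event rises by $\max|v|$. By Lemma~\ref{l:rise}, we may therefore also require $|v|\le Cw_\kappa$, after halving $c$.

Concatenate $L$ such paths and reflect. It follows that a given cell of the window with $h\ge H/2$ ends a \emph{steep} path with probability at least $e^{-CL}$. This means a path of length $L\kappa'$ whose slopes are within $CLw_\kappa$ of the final one, and whose initial slope is at least $Lw_\kappa/5$ below the final one.

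\emph{One trial.} For $Y=L^{1.8}\kappa\in\mathcal Y$, let $y_0$ be the largest dyadic number not exceeding $\Lambda^{-10}\kappa$, and put
\[y_1=y_0+L\kappa'\le2L\kappa,\qquad W=L^{0.95}w_\kappa.\]
By \eqref{e:doubling} and \eqref{e:growth},
\begin{equation}\label{e:sizes}
\Lambda w_{y_0}\le w_\kappa,\qquad w_{2L\kappa}\le CL^{0.51}w_\kappa,\qquad w_Y\le CL^{0.92}w_\kappa.
\end{equation}
We take $L$ large, so that in particular $\psi w_Y\le W$.

Condition on the sites beyond $Y$. For a cell $(h,v)$ at time $Y$, write $\bar v=(h-h_0)/Y$. Call it a \emph{candidate} if it is viable, $|v|\le4V$ and $|\bar v|\le5V$. If there is no candidate, the environment is not good, by Lemma~\ref{l:local}(ii), and we declare the trial successful. Otherwise choose a candidate minimizing $\max(\bar v,2v-\bar v)$. Let $m$ be the minimum and $d=(v-\bar v)_+$, so that $m=\bar v+2d$. The cell $\mathsf c=(h,m-d+W)$ is viable, since its slope exceeds $v$. We measure heights by $\hat h_z=h_z-h_0-mz$.

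For $\Delta\in\{W,2W,4W,\dots\}$, let $\mathcal B_\Delta[y,y']$ be the event that some path starting at time $y$, with times in $[y,y']$, $|v_z-m|\le\Delta$ and $|\hat h_z|\le2\Delta z$, rises by $\Delta/14$. The trial is \emph{successful} if both of the following hold.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The cell $\mathsf c$ ends a $W/10$-flat path on $[y_1,Y]$, and no $\mathcal B_\Delta[y_1,Y]$ occurs.
\item\label{S2} The first cell of that path, chosen by a fixed rule, ends a steep path on $[y_0,y_1]$, and no $\mathcal B_\Delta[y_0,y_1]$ occurs.
\end{enumerate}
The straight line through $\mathsf c$ with slope $m-d+W$ has $\hat h_0=-(d+W)Y$. Also, $(d+CLw_\kappa)y_1\le CL^{-0.75}(d+W)Y$. So under \ref{G1} the steep path, and any $w_\kappa$-flat extension of it back to time $0$, satisfy
\begin{equation}\label{e:where}
-1.2\,(d+W)Y\le\hat h_z\le-0.8\,(d+W)Y.
\end{equation}

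\emph{In a good environment, success contradicts \eqref{e:future}.} Extend the steep path back to time $0$, using \ref{G3} and \eqref{e:sizes}. We reach a viable cell at height $h_0-t$, with $0\le t\le1.2(d+W)Y\le12VY$. Its slope is at most
\[m-d+1.1W-Lw_\kappa/5+w_\kappa\le m-d-9W.\]
If \eqref{e:future} holds, it follows that $-b(h_0)\le m-7W$.

Take a path from $(h_0,-b(h_0))$ as in Lemma~\ref{l:local}(ii), and let $\mu_z$ be its smallest slope on $[0,z]$. Its cell at time $Y$ is a candidate. By \ref{G1} and the minimality of $m$, there is a first time $z\le Y$ with $2v_z-\mu_z\ge m-W$. On $[0,z]$ its slopes lie in $[\mu_z,m]$, and $m-\mu_z\ge7W$. Hence it rises by
\[v_z-\mu_z\ge\tfrac12(m-\mu_z-W)\ge\tfrac37(m-\mu_z).\]
It rises by at most $w_\kappa$ on $[0,y_0]$. So, before time $z$, it rises by $(m-\mu_z)/7$ within $[y_0,y_1]$ or within $[y_1,Y]$. Then $\mathcal B_\Delta$ occurs on that interval for the least $\Delta\ge m-\mu_z$, a contradiction.

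\emph{Probability of success.} At a cost $o(1)$, we may assume \ref{G1} on each of the two intervals. By Lemmas~\ref{l:rise} and~\ref{l:flat} and \eqref{e:sizes}, \ref{S1} fails with probability at most $Ce^{-cW/w_Y}+o(1)\le1/2$. Condition now on the sites beyond $y_1$. The steep path exists with probability at least $e^{-CL}$, and Lemma~\ref{l:rise} gives
\[\pr(\mathcal B_\Delta[y_0,y_1])\le C\exp\big(-c\Delta/(L^{0.51}w_\kappa)\big).\]
The values $\Delta>WY/(10y_1)\ge L^{1.75}w_\kappa/20$ contribute at most $Ce^{-cL^{1.24}}$, which is much less than $e^{-CL}$.

For the smaller $\Delta$, the paths in $\mathcal B_\Delta[y_0,y_1]$ have $|\hat h_z|\le WY/5$. Consider the flow line of slope $m$ started from $\hat h=-WY/2$ at time $y_0$. These paths lie above it, while the steep path lies below it by \eqref{e:where}. Since the line has positive heights, the columns below it determine both the line and the existence of a steep path below it. The renumbered columns above it determine whether some path above it, with $|\hat h_{y_0}|\le2\Delta y_0$ and $|v-m|\le\Delta$, rises by $\Delta/14$ before time $y_1$. By \ref{P3} the two events are independent, and by Lemma~\ref{l:rise} the second has total probability at most $1/2$ over all $\Delta\ge W$. So the trial succeeds with conditional probability at least $e^{-CL}/8$.

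\emph{Many trials.} Given the sites beyond $Y$, the trial uses only the sites in $(y_0,Y]$, and $Y/y_0\le2L^{1.8}\Lambda^{10}$. We can thus choose of order $\log K/\log\log K$ elements of $\mathcal Y$ with disjoint intervals $(y_0,Y]$. Perform their trials in decreasing order of $Y$. They are independent of $\F_x$, and on the event in the statement all of them fail.
\end{proof}

\section{One-scale estimates}\label{s:one}

It remains to prove Lemmas~\ref{l:rise} and~\ref{l:flat}. Only Section~\ref{s:paths} and the definitions of $p$, $s$ and $w_\ell$ are used here.

\begin{proof}[Proof of Lemma~\ref{l:rise}]
Fix an integer $g\ge1$. A \emph{band} at level $q$ is the region within height $\ell g$ of a flow line of constant slope $q$, during $[0,\ell]$. A \emph{climb} is a path that starts in the band with slope $q$ and reaches slope $q+g$ by time $\ell$, with all slopes in between. By \ref{P3}, a given band has a climb with probability at most $p(\ell,g)$. The same bound holds, conditionally on the past, for climbs starting at or after a stopping time.

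Let $\Delta\ge g$ and $|q|\le\Delta$. Start flow lines of slope $q$ from the multiples of $\ell g$ in $[-4\ell\Delta,4\ell\Delta]$. By \ref{P3} and \eqref{e:noise}, their bands cover the region $|h|\le\ell\Delta$, except with probability $C(\Delta/g)e^{-cg}$.

Outside an event of probability $Ce^{-cg}$, all paths counted by $p(\ell,2g)$ keep $|h|\le10\ell g$. By \ref{P1}, such a path contains a climb at level $0$ followed by a climb at level $g$. Therefore
\[p(\ell,2g)\le C_0\,p(\ell,g)^2+C_0e^{-c_0g}.\]
Set $p_0=1/(2eC_0)$, and choose $g_0$ so large that $4C_0^2e^{-c_02^jg_0}\le e^{-2^{j+1}}$ for all $j\ge0$. Induction gives $2C_0\,p(\ell,2^js(\ell))\le e^{-2^j}$.

Now take $g$ and $\Delta$ as in the lemma. We may assume $g\ge2s(\ell)$. Let $g'$ be the largest dyadic number not exceeding $g/2$. A path that rises by $g$ contains a climb of size $g'$ at a level in $g'\Z$. A union bound over $C(\Delta/g)^2$ bands gives the first assertion. For the second, by \ref{P4} the paths keep $|h|\le5\ell\Delta$ except with probability $Ce^{-c\Delta}$.
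\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:flat}]
\emph{A flat path exists somewhere.} Let $\bar w=\lceil w_\ell\rceil$ and $R=[0,\ell\bar w)\times[0,\bar w)$. A \emph{tile} of level $i$ is a translate of $R$ by a vector $(h,i\bar w)$. Let $N_i$ be the number of tiles of level $i$ needed to cover the cells of that level reached from $R$ at time $\ell$. For $\theta>0$, put $Z=\max_\eta\E\sum_ie^{\theta i}N_i$. By \ref{P3} and induction, $\E e^{\theta X_{m\ell}/\bar w}\le e^\theta Z^m$ for all $m$. Jensen's inequality and \eqref{e:mean} force $Z\ge1$.

The \emph{class} of a path from $R$ is the least dyadic $A$ such that its slopes satisfy $|v|\le A\bar w$. By \ref{P4}, the number of tiles needed for the endpoints of class $A$ has second moment at most $CA^4$. For $A\ge4$, a path of class $A$ either ends with slope at most $-A\bar w/4$ or rises by $A\bar w/4$. By Lemma~\ref{l:rise} and Cauchy--Schwarz, this class contributes at most $CA^2(e^{-\theta A/4}+e^{\theta A-cA})$ to $Z$.

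Fix $\theta$ small, and then $A_0$ so large that the classes $A>A_0$ contribute at most $1/2$. Cauchy--Schwarz now shows that, with probability at least $c$, some path of length $\ell$ from $R$ has $|v|\le A_0\bar w$. This holds for one balanced $\eta$. By \ref{P3} it holds for all of them, after doubling $A_0$.

\emph{Independent attempts.} Divide the environment into strips by flow lines of slope $0$, started $A_1\ell\bar w$ apart. If $A_1$ is large, then by \ref{P4} each strip contains, with probability at least $c/2$, such a path started near its middle. The strips are independent. So for every integer $\Delta\ge1$, with probability at least $1-Ce^{-c\Delta/w_\ell}$, there is a path of length $\ell$ with $|v|\le\Delta$ that starts at a height in $(0,\ell\Delta]$.

By \ref{P4}, except with probability $Ce^{-c\Delta}$, this path is overtaken by every path of length $\ell/2$ that starts at a height in $(-\ell\Delta,0]$ and has slopes at least $10\Delta$. Splicing gives a path of length $\ell$ from the same cell, with slopes at least $-\Delta$. We apply this after translations by $\ell\Delta\Z\times\Delta\Z$, in the sense of \ref{P3}. When the relevant translate succeeds, we can double the length of a path while lowering the bound on its slopes by at most $12\Delta$.

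\emph{Joining the scales.} Let $t\ge1$. For $\ell_i=2^{-i}\ell\ge2$, take $\Delta_i=\lceil t2^{-i/20}w_\ell\rceil$. Then $\sum_i\Delta_i\le Ctw_\ell$ and $\Delta_i/w_{\ell_i}\ge t2^{i/20}$. From any cell of $[0,\ell w_\ell]\times[0,w_\ell]$, take one step that loses at most $1$ in slope, and then double the length repeatedly. At scale $\ell_i$, at most $C8^i$ translates are relevant. So the construction works for all these cells at once, except with probability
\[\sum_iC8^i\exp(-ct2^{i/20})\le Ce^{-ct}.\]
The resulting paths lose at most $Ctw_\ell$ in slope. By Lemma~\ref{l:rise}, applied up to the first time a path gains $tw_\ell$, none gains that much, except with probability $Ce^{-ct}$. They are thus $Ctw_\ell$-flat, which proves the lemma.
\end{proof}

\end{document}
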